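\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\T{\mathbb{T}}
\newcommand\cE{\mathcal{E}}
\newcommand\cL{\mathcal{L}}
\newcommand\cD{\mathcal{D}}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\allowdisplaybreaks

\begin{document}

\title[Dispersive decay and modified scattering for large data]{Dispersive decay and modified scattering for large solutions of the mass-subcritical nonlinear Schr\"odinger equation}
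\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove modified scattering for the defocusing nonlinear Schr\"odinger equation with the long-range nonlinearity $|u|^{2/d}u$, in every dimension $d$ and for all initial data with finite energy and variance. The result extends to $|u|^pu$ with $\frac{8}{5d}<p<\frac2d$. We also enlarge the range of Lebesgue exponents for which large solutions are known to decay at the linear rate, and we prove large-data scattering in the weighted energy space for a range of powers below the Strauss exponent.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

We consider the long-time behavior of large solutions to the {\em defocusing mass-subcritical nonlinear Schr\"odinger equation}
\begin{equation}\label{NLS}\tag{NLS}
\begin{cases} iu_t+\Delta u-|u|^pu=0,\\ u(0,x)=u_0(x)\in\Sigma.\end{cases}
\end{equation}
Here $x\in\R^d$ with $d\geq1$, the power satisfies $0<p<\frac4d$, and
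\begin{equation*}
\Sigma=\{h\in H^1(\R^d): xh\in L^2\},\qquad \|h\|_\Sigma=\|h\|_{H^1}+\|xh\|_{L^2}.
\end{equation*}
The space $\Sigma$ is adapted to the vector field $J(t)=x+2it\nabla=e^{it\Delta}xe^{-it\Delta}$. We call $(\gamma,r)$ {\em admissible} if $2<\gamma\leq\infty$, $2\leq r<\infty$, and $\frac2\gamma+\frac dr=\frac d2$. The following facts are classical; see \cite{GV} and \cite[Chapters 4, 6, and 7]{Caz}.

\begin{theorem}[Well-posedness]\label{well-posedness}
For every $u_0\in\Sigma$, \eqref{NLS} has a unique solution $u\in C(\R;\Sigma)$. It conserves mass and energy, and $u,\nabla u,Ju\in L^\gamma_{t,\mathrm{loc}}L^r_x$ for all admissible $(\gamma,r)$. It also obeys the pseudoconformal law
\begin{equation}\label{intro/pc}
\frac{d}{dt}\Big[\|Ju\|_{L^2}^2+\tfrac{8t^2}{p+2}\|u\|_{L^{p+2}}^{p+2}\Big]=\tfrac{4(4-dp)t}{p+2}\|u\|_{L^{p+2}}^{p+2}.
\end{equation}
\end{theorem}

We ask whether these solutions exhibit the {\em dispersive decay} of the linear flow,
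\begin{equation}\label{intro/decay}
\|u(t)\|_{L^q}\leq C\big(\|u_0\|_\Sigma,d,p,q\big)\,|t|^{-d(\frac12-\frac1q)},
\end{equation}
and what their asymptotic form is. For the mass-critical and energy-critical equations, Fan, Killip, Vi\c{s}an, and Zhao \cite{FKVZ} and Kowalski \cite{Kow} deduced dispersive decay from the scaling-critical spacetime bounds that underlie scattering. For \eqref{NLS} with large data, such bounds are known only when $p$ is at least the {\em Strauss exponent} $p_{\mathrm{St}}(d)$, the positive root of $dp^2+(d-2)p=4$. Below $p_{\mathrm{St}}$, the information in \eqref{intro/pc} is supercritical. It gives
\begin{equation}\label{intro/classical}
\|J(t)u(t)\|_{L^2}^2\lesssim t^{\frac{4-dp}{2}}\qtq{for}t\geq1,
\end{equation}
and it gives \eqref{intro/decay} only for $2\leq q\leq p+2$.

For $p\leq\frac2d$, the nonlinearity is {\em long-range} and solutions are not asymptotically free \cite{Barab,Caz}. At $p=\frac2d$, small solutions in dimensions $d\leq3$ are known to become free after a logarithmic correction of the phase \cite{HN}. This behavior is called {\em modified scattering}. To our knowledge, the only case in which it has been established for general large data is the completely integrable equation $d=1$, $p=2$; see \cite{DZ}. Our main result establishes it in every dimension, and also for a range of powers below $\frac2d$.

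\begin{theorem}\label{modified theorem}
Fix $d\geq1$ and $\frac{8}{5d}<p\leq\frac2d$. Set $\Lambda(t)=\int_1^tr^{-dp/2}dr$, so that $\Lambda(t)=\log t$ when $p=\frac2d$. There is $c=c(d,p)>0$ with the following property. For every $u_0\in\Sigma$, there is a unique $\Phi\in L^2(\R^d)$ such that
\begin{equation*}
\Big\|u(t,x)-t^{-\frac d2}\exp\Big(i\tfrac{|x|^2}{4t}-i\Lambda(t)\big|\Phi\big(\tfrac xt\big)\big|^p\Big)\Phi\big(\tfrac xt\big)\Big\|_{L^2_x}\leq C\big(\|u_0\|_\Sigma,d,p\big)\,t^{-c}
\end{equation*}
for all $t\geq1$.
\end{theorem}

No smallness, symmetry, or a priori decay is assumed. The corresponding statement for $t\to-\infty$ follows by time reversal.

Our second result extends \eqref{intro/decay} past $q=p+2$ for every mass-subcritical power. Define
\begin{equation}\label{intro/qstar}
q_*=\frac{2d(p+2+\kappa)}{2d+(d-2)\kappa},\qtq{where}
\kappa=\begin{cases}1,&\text{if }p\geq\frac1d,\\[2pt] \frac{dp}{2-dp},&\text{if }p<\frac1d.\end{cases}
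\end{equation}
Then $q_*>p+2$, and $q_*=\frac{2d(p+3)}{3d-2}$ when $p\geq\frac1d$.

\begin{theorem}\label{decay theorem}
Fix $d\geq1$, $0<p<\frac4d$, and $2\leq q<q_*$. Then \eqref{intro/decay} holds for all $u_0\in\Sigma$ and all $t\neq0$.
\end{theorem}

This additional decay carries the large-data scattering theory below the Strauss exponent. Let $p_*(d)$ be the positive root of
\begin{equation*}
2dp^2+(3d-2)p=12.
\end{equation*}
Then $\frac2d<p_*(d)<p_{\mathrm{St}}(d)$ in every dimension. For $d=1,2,3$, we have $p_*\approx2.212$, $1.303$, $0.946$, whereas $p_{\mathrm{St}}\approx2.562$, $1.414$, $1$.

\begin{theorem}\label{scattering theorem}
Fix $d\geq1$ and $p_*(d)<p<\frac4d$. For every $u_0\in\Sigma$, there exist $u_\pm\in\Sigma$ such that
\begin{equation*}
\lim_{t\to\pm\infty}\|e^{-it\Delta}u(t)-u_\pm\|_\Sigma=0.
\end{equation*}
Moreover, \eqref{intro/decay} holds for every $q$ such that $H^1(\R^d)\hookrightarrow L^q$. This includes $q=\infty$ when $d=1$.
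\end{theorem}

All three theorems come from a new monotonicity formula, which improves the exponent in \eqref{intro/classical} throughout the mass-subcritical range.

\begin{theorem}\label{key theorem}
Fix $d\geq1$ and $0<p<\frac4d$, and set $\mu=\max\big(\frac{4-dp}{3},\,2-dp\big)$. Given $u_0\in\Sigma$, let $\cE=\frac12\|J(1)u(1)\|_{L^2}^2+\frac{4}{p+2}\|u(1)\|_{L^{p+2}}^{p+2}$. Then
\begin{equation}\label{intro/key}
\|J(t)u(t)\|_{L^2}^2\leq12\,\cE\,t^{\mu}\qtq{for}t\geq1,
\end{equation}
and $t^{d/2}|u(t,tx)|$ converges in $L^2_x\cap L^{p+2}_x$ as $t\to\infty$. If $p\leq\frac1d$ and $u_0\neq0$, then also $\liminf_{t\to\infty}t^{-\mu}\|J(t)u(t)\|_{L^2}^2>0$.
\end{theorem}

Thus \eqref{intro/key} is optimal for $p\leq\frac1d$. We do not claim that it is optimal for larger $p$, nor that the thresholds $\frac{8}{5d}$, $q_*$, and $p_*$ are sharp. In particular, we do not obtain $L^\infty$-decay in the long-range case.

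The idea of the proof is as follows. After the pseudoconformal transformation, \eqref{NLS} describes a gas whose pressure is amplified as time approaches zero. The bound \eqref{intro/classical} allows the kinetic energy to grow as fast as the amplifying factor. However, the potential energy is convex along mass displacements, so a virial identity should show that the part of it available for conversion is, on average, at most twice the kinetic energy. This equipartition is what multiplies the exponent in \eqref{intro/classical} by $\frac23$.

To implement this, we center the virial identity at a moving reference density and measure displacement by optimal transport. The obstacle is the quantum stress, which has no apparent sign for a general reference density. The central observation, Proposition \ref{quantum}, is that it has a favorable sign when the reference density is the proximal point of the potential energy.

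\subsection*{Prior work}

Dispersive decay for critical equations under minimal hypotheses was obtained in \cite{FKVZ,Kow}; see \cite{QS} for the mass-critical equation in higher dimensions. Those estimates are linear in $\|u_0\|_{L^{q'}}$. Ours require data in $\Sigma$, but use no global spacetime bound.

The law \eqref{intro/pc} is due to Ginibre and Velo \cite{GV}. Large-data scattering in $\Sigma$ was proved by Tsutsumi \cite{Tsu} for $p>p_{\mathrm{St}}$, and by Cazenave--Weissler \cite{CW} and Nakanishi--Ozawa \cite{NO} for $p=p_{\mathrm{St}}$. For $\frac2d<p<p_{\mathrm{St}}$, solutions with data in $\Sigma$ scatter in the weaker topologies of $L^2$, by Tsutsumi--Yajima \cite{TY}, and $H^1$, by Burq--Georgiev--Tzvetkov--Visciglia \cite{BGTV}. Scattering under an assumed critical weighted bound is studied in \cite{KMMV}. Theorem \ref{modified theorem} can be viewed as the long-range counterpart of \cite{TY}.

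For $p=\frac2d$, modified wave operators were constructed by Ozawa \cite{Oza} and Ginibre--Ozawa \cite{GO}, and the small-data initial-value problem was solved by Hayashi--Naumkin \cite{HN}. Deift and Zhou \cite{DZ} treated all data in $\Sigma$ for the one-dimensional cubic equation by inverse scattering, with stronger conclusions than ours in that case. Cazenave and Naumkin \cite{CN} treated a class of nonvanishing, rapidly oscillating data in all dimensions. Georgiev and Ozawa \cite{GeO} obtained large-data results for $d=1,2$ assuming control of the $L^\infty$ norm. For general powers, weak convergence of the rescaled density was shown in \cite{CCH}.

Our proof draws on ideas from several other areas.
\begin{itemize}
\item Serre \cite{Serre} used Brenier maps \cite{Bre} as multipliers for the conservation laws of gas dynamics, where the stress tensor is nonnegative. A Morawetz weight determined implicitly by the mass density, of a different kind, appears in \cite{SZ}.
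\item The convexity in Lemma \ref{convexity} is McCann's \cite{McC}. The proximal point is one step of the scheme of Jordan, Kinderlehrer, and Otto \cite{JKO}, and we construct it by the duality argument of Gangbo \cite{Gan}.
\item Integral identities from the twice-differentiated Monge--Amp\`ere equation were used by Kolesnikov \cite{Kol}.
\item The form of our monotone quantity, and the factor $\frac23$, have analogues for damped motion in a convex potential; see \cite{SBC,ACR}.
\item The final reduction to an ordinary differential equation is close to the testing method of Ifrim and Tataru \cite{IT}.
\end{itemize}

\subsection*{Notation}

We write $A\lesssim B$ when $A\leq CB$ with $C$ depending only on $d$, $p$, the Lebesgue exponents involved, and $\|u_0\|_\Sigma$. By \eqref{intro/pc} and the conservation of energy, $\cE\lesssim1$.

The following exponents are fixed throughout:
\begin{equation}\label{notation/exponents}
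k=\tfrac p2,\qquad \nu=\tfrac{dp}{2},\qquad \alpha=2-\nu,\qquad \delta=\min\big(\tfrac\alpha3,\nu\big),\qquad \mu=\alpha-\delta.
\end{equation}
This agrees with the definition of $\mu$ in Theorem \ref{key theorem}, and $\kappa=2\delta/\mu$. For a density $\rho\geq0$, we define
\begin{equation*}
f(\rho)=\tfrac{2}{1+k}\rho^{1+k},\qquad P(\rho)=kf(\rho),\qquad U(\rho)=\int f(\rho)\,dx.
\end{equation*}
Note that $P'(\rho)=\rho f''(\rho)$.

For matrices, $M:N=\tr(M^tN)$, $I$ is the identity, and inequalities are in the sense of quadratic forms. Repeated indices are summed. The pushforward of $\rho$ by a map $X$ is written $X_\#\rho$.

\section{Transport theory}\label{transport}

In this section we work on a torus $\T=\R^d/L\Z^d$, which avoids all difficulties at spatial infinity. Functions on $\T$ are identified with periodic functions on $\R^d$, and spatial integrals are over $\T$. By a {\em deformation} we mean a smooth diffeomorphism $X$ of $\R^d$ such that $X(x)-x$ is periodic.

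We use the regularity theory of Caffarelli \cite{Caf}, in the periodic form due to Cordero-Erausquin \cite{Cor}.

\begin{lemma}[Regularity]\label{regularity}
Let $\theta:\R^d\to\R$ be convex with $\theta-\frac12|x|^2$ periodic. Suppose that $(\nabla\theta)_\#\rho=\sigma$ on $\T$, where $\rho$ and $\sigma$ are positive and have H\"older continuous derivatives of order $j\geq0$. Then $\theta$ has H\"older continuous derivatives of order $j+2$, the map $\nabla\theta$ is a diffeomorphism, and
\begin{equation}\label{MA}
\sigma(\nabla\theta)\det D^2\theta=\rho.
\end{equation}
\end{lemma}

\subsection{The proximal point}

\begin{proposition}[Proximal point]\label{proximal}
Let $\rho$ be smooth and positive on $\T$ and let $\tau>0$. There exist a smooth positive density $\sigma$ and a deformation $T=\nabla\theta$, with $D^2\theta>0$ and $T_\#\rho=\sigma$, such that the following hold.
\begin{enumerate}
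\item[(i)] Let $\psi=\tau f'(\sigma)=2\tau\sigma^k$. For each $x$, the point $y=T(x)$ minimizes $\frac12|x-y|^2+\psi(y)$. In particular, $T^{-1}(y)=y+\nabla\psi(y)$.
\item[(ii)] Among all deformations $X$, the map $T$ minimizes
\begin{equation*}
\tfrac12\int|x-X(x)|^2\rho\,dx+\tau U(X_\#\rho).
\end{equation*}
\end{enumerate}
\end{proposition}

\begin{proof}
Let $h(\xi)=\sup_{r\geq0}[r\xi-\tau f(r)]$. This function is convex, nondecreasing, and superlinear at $+\infty$, with $h'(\xi)=(\xi_+/2\tau)^{1/k}$. For continuous periodic $\psi$, define
\begin{equation*}
\psi^\flat(x)=\min_{y\in\R^d}\big[\tfrac12|x-y|^2+\psi(y)\big]\qtq{and}\cD(\psi)=\int\psi^\flat\rho-\int h(\psi).
\end{equation*}
We first show that $\cD$ has a positive maximizer.

Let $\xi_0=2\tau(\min\rho)^k$. Replacing $\psi$ by $\max(\psi,\xi_0)$ increases $\psi^\flat$ by at least $(\xi_0-\psi^\flat)_+\geq(\xi_0-\psi)_+$. It increases $h(\psi)$ by at most $(\min\rho)(\xi_0-\psi)_+$. Hence it does not decrease $\cD$.

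Next, for $\psi\geq\xi_0$, let $\hat\psi(y)=\max_x[\psi^\flat(x)-\frac12|x-y|^2]$. Then $\xi_0\leq\hat\psi\leq\psi$ and $\hat\psi^\flat=\psi^\flat$, so $\cD(\hat\psi)\geq\cD(\psi)$. It therefore suffices to maximize over periodic $\psi\geq\xi_0$ for which $\psi+\frac12|y|^2$ is convex. These functions are uniformly Lipschitz, and among them $\cD(\psi)\to-\infty$ as $\min\psi\to\infty$. The Arzel\`a--Ascoli theorem provides a maximizer $\psi$ in this class.

The function $\theta=\frac12|x|^2-\psi^\flat$ is the Legendre transform of $\psi+\frac12|y|^2$. Wherever $\theta$ is differentiable, the minimum defining $\psi^\flat(x)$ is attained only at $T(x)=\nabla\theta(x)$. For continuous periodic $\chi$, it follows that $\epsilon^{-1}[(\psi+\epsilon\chi)^\flat-\psi^\flat]\to\chi\circ T$ boundedly and almost everywhere as $\epsilon\to0$. Maximality then gives
\begin{equation*}
\int\chi(T)\rho=\int\chi\,h'(\psi).
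\end{equation*}
That is, $T_\#\rho=\sigma$, where $\sigma=h'(\psi)$ is positive and Lipschitz.

By Lemma \ref{regularity}, $\theta$ has two more derivatives than $\sigma$, and $D^2\theta>0$. Its Legendre transform $\psi+\frac12|y|^2$ has the same regularity as $\theta$, and hence so does $\sigma$. Iterating, all of these functions are smooth. This proves (i).

For any deformation $X$, we have $\frac12|x-X|^2\geq\psi^\flat-\psi(X)$ and $\tau f(X_\#\rho)\geq\psi\,X_\#\rho-h(\psi)$. So the quantity in (ii) is at least $\cD(\psi)$. Both inequalities are equalities for $X=T$, which proves (ii).
\end{proof}

Comparing $T$ with the identity in (ii) gives
\begin{equation}\label{proximal/trivial}
\tfrac12\int|x-T|^2\rho+\tau U(\sigma)\leq\tau U(\rho).
\end{equation}
In the next two results, we keep the notation of Proposition \ref{proximal} and write $H=D^2\theta$. By (i),
\begin{equation}\label{proximal/H}
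H(x)^{-1}=I+D^2\psi(y)\qtq{at}y=T(x).
\end{equation}

\begin{lemma}[Convexity]\label{convexity}
We have
\begin{equation}\label{convexity/1}
\frac1\tau\int|x-T|^2\rho\ \leq\ U(\rho)-U(\sigma)\ \leq\ \int P(\rho)(\tr H-d).
\end{equation}
Moreover, if $\rho'=X_\#\rho$ for a deformation $X$, then
\begin{equation}\label{convexity/2}
c_k\int\Big|(\rho')^{\frac{1+k}2}-\sigma^{\frac{1+k}2}\Big|^2\leq U(\rho')-U(\sigma)+\frac1{2\tau}\int|x-X|^2\rho,
\end{equation}
where $c_k>0$ depends only on $k$.
\end{lemma}

\begin{proof}
By \eqref{MA}, $U(\sigma)=\int f(\rho)(\det H)^{-k}$. The upper bound in \eqref{convexity/1} now follows from
\begin{equation*}
(\det H)^{-k}\geq1-k\log\det H\geq1-k(\tr H-d).
\end{equation*}
The same argument applied to $T^{-1}$ gives $U(\rho)-U(\sigma)\geq-\int P(\sigma)\Delta\psi$. As $\nabla P(\sigma)=\tau^{-1}\sigma\nabla\psi$, the right-hand side equals $\tau^{-1}\int\sigma|\nabla\psi|^2=\tau^{-1}\int|x-T|^2\rho$.

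For $r,r_0>0$, we have
\begin{equation*}
c_k\big|r^{\frac{1+k}2}-r_0^{\frac{1+k}2}\big|^2\leq f(r)-f(r_0)-f'(r_0)(r-r_0).
\end{equation*}
Indeed, by homogeneity we may take $r_0=1$, and then the ratio of the two sides extends to a positive continuous function on $[0,\infty]$. So the left-hand side of \eqref{convexity/2} is at most $U(\rho')-U(\sigma)+\tau^{-1}\int\psi(\sigma-\rho')$. Finally, Proposition \ref{proximal}(i) gives
\begin{equation*}
\int\psi(\sigma-\rho')=\int[\psi(T)-\psi(X)]\rho\leq\tfrac12\int|x-X|^2\rho.\qedhere
\end{equation*}
\end{proof}

\subsection{The quantum stress}

Since $p<\frac4d$, either $k\leq1$, or $d=1$ and $k<2$. This is what the following proposition requires.

\begin{proposition}[Sign of the quantum stress]\label{quantum}
We have
\begin{equation*}
\int\rho\,D^2\log\rho:H\,dx\leq0.
\end{equation*}
\end{proposition}

\begin{proof}
Let $W=-\log\sigma$. Subscripts denote derivatives, $H^{ij}$ are the entries of $H^{-1}$, and derivatives of $W$ are evaluated at $T(x)$. By \eqref{MA}, $\log\rho=\log\det H-W(\nabla\theta)$. Differentiating twice,
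\begin{equation}\label{quantum/1}
(\log\rho)_{ab}=H^{ij}\theta_{abij}-W_j\theta_{abj}-\tr\big(H^{-1}H_aH^{-1}H_b\big)-(H\,D^2W\,H)_{ab}.
\end{equation}
We multiply by $\rho\,\theta_{ab}$ and integrate.

We have $\rho H^{-1}=e^{-W(\nabla\theta)}\cof H$, and $\cof H$ is divergence-free. Hence $\partial_i(\rho H^{ij})=-\rho W_j$, and the first two terms of \eqref{quantum/1} contribute
\begin{equation*}
\int\theta_{ab}\,\partial_i\big(\rho H^{ij}\theta_{abj}\big)=-\int\rho H^{ij}\theta_{abi}\theta_{abj}\leq0.
\end{equation*}
The matrix $\tr(H^{-1}H_aH^{-1}H_b)$ is the Gram matrix of the symmetric matrices $H^{-1/2}H_aH^{-1/2}$, so the third term also contributes a nonpositive amount. Changing variables to $y=T(x)$ and using \eqref{proximal/H}, it remains to show that
\begin{equation*}
\int\sigma\tr\big[(I+D^2\psi)^{-3}D^2W\big]dy\geq0.
\end{equation*}
As $\sigma$ is a multiple of $\psi^{1/k}$, this integral is a positive multiple of
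\begin{equation*}
\mathcal I=\int\psi^{\frac1k-1}\tr\Big[(I+D^2\psi)^{-3}\Big(\frac{\nabla\psi\otimes\nabla\psi}{\psi}-D^2\psi\Big)\Big]dy.
\end{equation*}

Suppose that $k\leq1$. Each eigenvalue $\omega$ of $D^2\psi$ exceeds $-1$, and so satisfies $\omega(1+\omega)^{-3}\leq\omega$. Discarding the nonnegative gradient term,
\begin{equation*}
\mathcal I\geq-\int\psi^{\frac1k-1}\Delta\psi=\big(\tfrac1k-1\big)\int\psi^{\frac1k-2}|\nabla\psi|^2\geq0.
\end{equation*}

Now suppose that $d=1$ and $k<2$. Write $\omega=\psi''$ and $r=\psi'/\sqrt\psi$, and let $\chi(r)=\int_0^r(1+\xi^2)^{-3}d\xi$. Since $(1+\omega)^{-3}$ is decreasing in $\omega>-1$,
\begin{equation*}
\mathcal I=\int\psi^{\frac1k-1}\frac{r^2-\omega}{(1+\omega)^3}\geq\int\psi^{\frac1k-1}(r^2-\omega)\chi'(r).
\end{equation*}
We add to the last integrand the exact derivative
\begin{equation*}
\big[\psi^{\frac1k-\frac12}\chi(r)\big]'=\psi^{\frac1k-1}\Big[\big(\tfrac1k-\tfrac12\big)r\chi(r)+\big(\omega-\tfrac12r^2\big)\chi'(r)\Big].
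\end{equation*}
This yields
\begin{equation*}
\mathcal I\geq\int\psi^{\frac1k-1}\Big[\big(\tfrac1k-\tfrac12\big)r\chi(r)+\tfrac12r^2\chi'(r)\Big]\geq0.\qedhere
\end{equation*}
\end{proof}

\subsection{A transport virial inequality}

\begin{definition}[Periodic flow]\label{flow}
Fix $0<s_0<1$. A {\em periodic flow} on $[s_0,1]\times\T$ consists of a density $\rho>0$ and a vector field $m$, both in $C^1_sC^\infty_x$, a symmetric matrix field $S\in C_sC^1_x$, and a continuous vector field $b$, such that
\begin{equation}\label{flow/equations}
\partial_s\rho+\dv m=0,\qquad \partial_sm+\dv(S-D^2\rho)+s^{-\alpha}\nabla P(\rho)=b,
\end{equation}
and
\begin{equation}\label{flow/positivity}
m\otimes m+\nabla\rho\otimes\nabla\rho\leq\rho S.
\end{equation}
\end{definition}

Given a periodic flow, let $V=m/\rho$. Let $X_{s,s_1}$ be the flow map of $V$ from time $s_1$ to time $s$. It is a deformation, it is $C^2$ in $s$, and it pushes $\rho(s_1)$ forward to $\rho(s)$.

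\begin{proposition}[Virial inequality]\label{virial}
Consider a periodic flow and a positive function $\tau\in C^2([s_0,1])$. Let $T_s$ and $\sigma_s$ be given by Proposition \ref{proximal} for $\rho(s)$ and $\tau(s)$. Define
\begin{equation*}
\Psi(s)=\tfrac12\int|x-T_s|^2\rho+\tau U(\sigma_s)\qtq{and}A(s)=\int m\cdot(x-T_s)+\tau'U(\sigma_s).
\end{equation*}
Then $A(s)-Cs$ is nonincreasing for some constant $C$, and $\Psi$ is Lipschitz with $\Psi'=A$ almost everywhere. Moreover, for almost every $s$,
\begin{equation}\label{virial/main}
A'\leq\int\tr S-s^{-\alpha}\big[U(\rho)-U(\sigma_s)\big]+\tau''U(\sigma_s)+\int b\cdot(x-T_s).
\end{equation}
\end{proposition}

\begin{proof}
For $s_1\in[s_0,1]$, define
\begin{equation*}
\Psi_{s_1}(s)=\tfrac12\int|X_{s,s_1}-T_{s_1}|^2\rho(s_1)+\tau(s)U(\sigma_{s_1}).
\end{equation*}
Using $T_{s_1}\circ X_{s,s_1}^{-1}$ as a competitor in Proposition \ref{proximal}(ii), we see that $\Psi\leq\Psi_{s_1}$, with equality at $s_1$. Also, $\Psi_{s_1}'(s_1)=A(s_1)$. By \eqref{proximal/trivial}, $|\Psi_{s_1}''(s)|\leq C$ uniformly in $s$ and $s_1$. Therefore
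\begin{equation*}
\Psi(s)\leq\Psi(s_1)+A(s_1)(s-s_1)+\tfrac C2(s-s_1)^2.
\end{equation*}
Adding this to the same inequality with $s$ and $s_1$ exchanged shows that $A(s)-Cs$ is nonincreasing. The two inequalities also show that $\Psi$ is Lipschitz, and that $\Psi'=A$ wherever $A$ is continuous.

Let $s_1$ be an interior point at which $A$ is differentiable. Comparing the second-order expansions of $\Psi$ and $\Psi_{s_1}$ gives
\begin{equation}\label{virial/1}
A'(s_1)\leq\Psi_{s_1}''(s_1)=\int\rho|V|^2+\int\rho(\partial_sV+V\cdot\nabla V)\cdot(x-T)+\tau''U(\sigma),
\end{equation}
where everything on the right is evaluated at $s=s_1$.

Let $R=S-\rho^{-1}(m\otimes m+\nabla\rho\otimes\nabla\rho)$, which is nonnegative by \eqref{flow/positivity}. The equations \eqref{flow/equations} give
\begin{equation*}
\rho(\partial_sV+V\cdot\nabla V)=b-\dv\big[R-\rho D^2\log\rho+s^{-\alpha}P(\rho)I\big].
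\end{equation*}
Integrating by parts, the middle term of \eqref{virial/1} equals
\begin{equation*}
\int b\cdot(x-T)+\int\big[R-\rho D^2\log\rho+s^{-\alpha}P(\rho)I\big]:(I-H).
\end{equation*}
By $R:H\geq0$, Proposition \ref{quantum}, and \eqref{convexity/1}, the second integral is at most
\begin{equation*}
\int\Big(\tr R+\frac{|\nabla\rho|^2}{\rho}\Big)-s^{-\alpha}\big[U(\rho)-U(\sigma)\big].
\end{equation*}
Since $\rho|V|^2+\tr R+|\nabla\rho|^2/\rho=\tr S$, this proves \eqref{virial/main}.
\end{proof}

\section{Proof of Theorem \ref{key theorem}}\label{key}

Define $v(s)$ for $0<s\leq1$ by the pseudoconformal transformation
\begin{equation}\label{key/transform}
u(t,x)=t^{-\frac d2}e^{i\frac{|x|^2}{4t}}\,\overline{v}\big(\tfrac1t,\tfrac xt\big).
\end{equation}
Then $v\in C((0,1];\Sigma)$ solves
\begin{equation}\label{key/equation}
iv_s+\Delta v=s^{-\alpha}|v|^pv.
\end{equation}
With $s=1/t$, we have
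\begin{equation}\label{key/dictionary}
\|u(t)\|_{L^q}=t^{-d(\frac12-\frac1q)}\|v(s)\|_{L^q}\qtq{and}\|J(t)u(t)\|_{L^2}^2=4\|\nabla v(s)\|_{L^2}^2.
\end{equation}

We introduce the quantities
\begin{gather*}
\rho=|v|^2,\qquad m=2\im(\overline v\nabla v),\qquad S=4\re(\nabla\overline v\otimes\nabla v),\\
K(s)=\int_{\R^d}\tr S=4\|\nabla v(s)\|_{L^2}^2,\qquad E(s)=\tfrac12K(s)+s^{-\alpha}U(\rho(s)).
\end{gather*}
Then $E(1)=\cE$, and \eqref{intro/pc} becomes
\begin{equation}\label{key/energy}
E'=-\alpha s^{-\alpha-1}U(\rho).
\end{equation}
In particular, $(s^\alpha E)'=\frac\alpha2s^{\alpha-1}K\geq0$. This gives the classical bound
\begin{equation}\label{key/classical}
U(\rho(s'))\leq\tfrac12s^\alpha K(s)+U(\rho(s))\leq\cE\qtq{for}0<s'\leq s\leq1.
\end{equation}
We also have $\|xv(s)\|_{L^2}=t^{-1}\|xu(t)\|_{L^2}\leq t^{-1}\|Ju\|_{L^2}+2\|\nabla u\|_{L^2}$. Together with \eqref{key/classical} and the conservation laws, this yields
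\begin{equation}\label{key/bounded}
\|v(s)\|_{L^2}+\|v(s)\|_{L^{p+2}}+\|xv(s)\|_{L^2}\lesssim1.
\end{equation}

Theorem \ref{key theorem} will follow from the next proposition, which is also the input for Sections \ref{decay} and \ref{long-range}.

\begin{proposition}\label{main estimate}
For all $0<s'\leq s\leq1$,
\begin{equation}\label{key/K}
K(s)\leq12\,\cE s^{-\mu}
\end{equation}
and
\begin{equation}\label{key/Cauchy}
\big\||v(s)|^{1+k}-|v(s')|^{1+k}\big\|_{L^2}^2\lesssim s^\delta.
\end{equation}
\end{proposition}

\subsection{Periodic approximation}

The functions $\rho$, $m$, $S$, and $P(\rho)$ are continuous in $s$ with values in $L^1(\R^d)$. They satisfy \eqref{flow/equations} on $\R^d$ with $b=0$, in the sense of distributions. These are the usual local conservation laws for mass and momentum. At our regularity, they follow by mollifying \eqref{key/equation} and passing to the limit, using the local Strichartz bound for $\nabla v$ in $L^{p+2}_x$. In addition, for every $\xi\in\R^d$,
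\begin{equation*}
(m\cdot\xi)^2+(\nabla\rho\cdot\xi)^2=4|v|^2|\xi\cdot\nabla v|^2=\rho\,\xi\cdot S\xi,
\end{equation*}
so \eqref{flow/positivity} holds. By the Cauchy--Schwarz inequality, \eqref{flow/positivity} is preserved when triples $(\rho,m,S)$ with $\rho\geq0$ and $S\geq0$ are summed or averaged.

\begin{lemma}[Approximation]\label{approximation}
Fix $s_0,\epsilon\in(0,1)$. There exist $L>0$ and a periodic flow $(\tilde\rho,\tilde m,\tilde S,b)$ on $[s_0,1]\times\R^d/L\Z^d$ such that, with $Q=[-\frac L2,\frac L2)^d$,
\begin{equation*}
\|\tilde\rho\,1_Q-\rho\|_{L^{1+k}(\R^d)}\leq\epsilon,\qquad\int_Q\frac{|\tilde m|^2}{\tilde\rho}\leq K,\qquad\int_Q\tr\tilde S\leq K+\epsilon
\end{equation*}
for all $s\in[s_0,1]$, and
\begin{equation*}
\int_{s_0}^1\int_Q\frac{|b|^2}{\tilde\rho}\,dx\,ds\leq\epsilon^2.
\end{equation*}
\end{lemma}

\begin{proof}
Let $\phi\in C_c^\infty$ be a probability density supported near the origin. Set
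\begin{equation*}
\rho_0=\rho*\phi,\qquad m_0=m*\phi,\qquad S_0=S*\phi+s^{-\alpha}\big[P(\rho)*\phi-P(\rho_0)\big]I.
\end{equation*}
These solve \eqref{flow/equations} on $\R^d$ with no forcing. The triple $(\rho_0,m_0,S*\phi)$ satisfies \eqref{flow/positivity}, and $S_0\geq S*\phi$ by Jensen's inequality. Furthermore,
\begin{equation*}
\int_{\R^d}\tr S_0=K+dk\,s^{-\alpha}\big[U(\rho)-U(\rho_0)\big].
\end{equation*}
The set $\{\rho(s):s_0\leq s\leq1\}$ is compact in $L^1\cap L^{1+k}$. So we may fix $\phi$ such that $\|\rho_0-\rho\|_{L^{1+k}}\leq\epsilon/2$ and $\int\tr S_0\leq K+\epsilon$ on $[s_0,1]$.

For $n\in\Z^d$, let $\rho_n=\rho_0(\cdot+Ln)$, and define $m_n$ and $S_n$ likewise. Set
\begin{gather*}
\tilde\rho=L^{-d-1}+\sum_n\rho_n,\qquad\tilde m=\sum_nm_n,\qquad\tilde S=\sum_nS_n,\\
b=s^{-\alpha}\sum_n\big[P'(\tilde\rho)-P'(\rho_n)\big]\nabla\rho_n.
\end{gather*}
These satisfy \eqref{flow/equations} and \eqref{flow/positivity}. They have the regularity required in Definition \ref{flow}, by the equations and because $\rho,m,S,P(\rho)\in C_sL^1_x$. The bound on $\tilde S$ is immediate. The bound on $\tilde m$ follows from \eqref{flow/positivity} for the periodization of $(\rho_0,m_0,S*\phi)$.

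Now let $L\to\infty$ with $\phi$ fixed. Then $\tilde\rho\leq1+\|\phi\|_{L^\infty}\|\rho\|_{L^1}$ for large $L$, and $\tilde\rho\to\rho_0$ pointwise. Also,
\begin{equation*}
\|\tilde\rho\,1_Q-\rho_0\|_{L^1}=L^{-1}+2\int_{\R^d\setminus Q}\rho_0\to0
\end{equation*}
uniformly in $s$. By interpolation, the same convergence holds in $L^{1+k}$. Finally, $|\nabla\rho_0|^2\leq\rho_0\tr(S*\phi)$ and the Cauchy--Schwarz inequality give
\begin{equation*}
\int_Q\frac{|b|^2}{\tilde\rho}\leq s^{-2\alpha}\int_{\R^d}\big|P'(\tilde\rho)-P'(\rho_0)\big|^2\tr(S*\phi).
\end{equation*}
The integral of the right-hand side over $[s_0,1]$ tends to zero by dominated convergence. It therefore suffices to take $L$ large.
\end{proof}

\subsection{The monotone quantity}

\begin{proof}[Proof of Proposition \ref{main estimate}]
Fix $s_0\in(0,1)$ and take the periodic flow from Lemma \ref{approximation}. In this proof, the constants in $O(\cdot)$ may depend on $s_0$ and $u$, but not on $\epsilon$. In particular, $U(\tilde\rho)=U(\rho)+O(\epsilon)$.

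We apply Proposition \ref{virial} with
\begin{equation}\label{key/parameters}
\tau(s)=\lambda s^\nu,\qtq{where}\lambda=\frac{1}{\delta\nu+\beta}\qtq{and}\beta=\delta|1-\mu|.
\end{equation}
The quantity that we will show to be almost monotone is
\begin{equation*}
\cL(s)=s^\mu E(s)-\delta s^{\mu-1}A(s)-\beta s^{\mu-2}\Psi(s).
\end{equation*}
To analyze it, define $G$, $Y$, $\zeta$, and $z\geq0$ by
\begin{align*}
G&=s^{-\alpha}\big[U(\tilde\rho)-U(\sigma_s)\big],&Y&=s^{-\alpha}U(\sigma_s),\\
z^2&=s^{-2}\int|x-T_s|^2\tilde\rho,&\zeta&=s^{-1}\int\tilde m\cdot(x-T_s).
\end{align*}
Since $\nu-2=-\alpha$, we have
\begin{equation}\label{key/expansion}
E=\tfrac12K+G+Y+O(\epsilon),\qquad s^{-1}A=\zeta+\lambda\nu Y,\qquad s^{-2}\Psi=\tfrac12z^2+\lambda Y.
\end{equation}
The virial inequality \eqref{virial/main} becomes
\begin{equation}\label{key/virial}
A'\leq K-G+\lambda\nu(\nu-1)Y+\eta(s),
\end{equation}
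where $\eta=\epsilon+|\int b\cdot(x-T_s)|$. By \eqref{proximal/trivial} and Lemma \ref{approximation}, $\int_{s_0}^1\eta\,ds=O(\epsilon)$. Finally, Lemma \ref{approximation}, the lower bound in \eqref{convexity/1}, and $\delta\leq\nu$ give
\begin{equation}\label{key/constraints}
|\zeta|\leq z\sqrt K\qtq{and}G\geq\lambda^{-1}z^2\geq(\delta^2+\beta)z^2.
\end{equation}

We first show that $\cL$ is coercive. As $\lambda(\delta\nu+\beta)=1$, the terms involving $Y$ cancel, and
\begin{equation*}
s^{-\mu}\cL=\tfrac12K+G-\delta\zeta-\tfrac\beta2z^2+O(\epsilon).
\end{equation*}
By \eqref{key/constraints},
\begin{equation*}
\delta|\zeta|+\tfrac\beta2z^2\leq\tfrac13K+\big(\tfrac34\delta^2+\tfrac\beta2\big)z^2\leq\tfrac13K+\tfrac34G.
\end{equation*}
Since $Y\geq0$, it follows that
\begin{equation}\label{key/coercive}
\tfrac16K+\tfrac14G-O(\epsilon)\leq s^{-\mu}\cL\leq2E+O(\epsilon).
\end{equation}

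We next differentiate $\cL$. By \eqref{key/energy} and $\alpha-\mu=\delta$, for almost every $s$,
\begin{equation*}
s^{1-\mu}\cL'=\tfrac\mu2K-\delta s^{-\alpha}U(\rho)-\delta A'-\big[\delta(\mu-1)+\beta\big]s^{-1}A+\beta(2-\mu)s^{-2}\Psi.
\end{equation*}
We insert \eqref{key/expansion} and \eqref{key/virial}. The terms involving $G$ cancel. The coefficient of $Y$ is
\begin{equation*}
-\delta-\lambda(\nu+\mu-2)(\delta\nu+\beta),
\end{equation*}
which vanishes because $\nu+\mu-2=-\delta$. What remains is
\begin{equation}\label{key/derivative}
s^{1-\mu}\cL'\geq\big(\tfrac\mu2-\delta\big)K-\big[\delta(\mu-1)+\beta\big]\zeta+\tfrac\beta2(2-\mu)z^2-O(\eta).
\end{equation}

If $p\geq\frac1d$, then $\mu=2\delta\leq1$ and $\beta=\delta(1-\mu)$. The first two terms on the right of \eqref{key/derivative} vanish, and the third is nonnegative. If $p<\frac1d$, then $\delta=\nu<\frac12$, $\mu=2-2\nu$, and $\beta=\nu(1-2\nu)$. By \eqref{key/constraints}, the first three terms then sum to
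\begin{equation*}
(1-2\nu)\big(K-2\nu\zeta+\nu^2z^2\big)\geq(1-2\nu)\big(\sqrt K-\nu z\big)^2\geq0.
\end{equation*}
In both cases, $\cL'\geq-O(\eta)$ almost everywhere.

By Proposition \ref{virial}, $\cL$ is the sum of a Lipschitz function and a nondecreasing function. Hence $\cL(s)\leq\cL(1)-\int_s^1\cL'\leq\cL(1)+O(\epsilon)$. With \eqref{key/coercive}, this gives
\begin{equation}\label{key/conclusion}
\tfrac16K(s)+\tfrac14G(s)\leq2\cE s^{-\mu}+O(\epsilon)\qtq{for}s_0\leq s\leq1.
\end{equation}
As $G\geq0$, letting $\epsilon\to0$ and then $s_0\to0$ proves \eqref{key/K}.

We turn to \eqref{key/Cauchy}. Let $s_0\leq s'\leq s\leq1$, and let $X=X_{s',s}$ be the flow map of $\tilde m/\tilde\rho$. By Minkowski's inequality, Lemma \ref{approximation}, and \eqref{key/K},
\begin{equation*}
\frac1{\tau(s)}\int|x-X|^2\tilde\rho(s)\leq\frac1{\tau(s)}\Big(\int_{s'}^s\sqrt K\Big)^2\lesssim s^{2-\mu-\nu}=s^\delta.
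\end{equation*}
Here we used $\mu<2$. By \eqref{key/classical} and \eqref{key/conclusion},
\begin{equation*}
U(\tilde\rho(s'))-U(\sigma_s)\leq\tfrac12s^\alpha K(s)+s^\alpha G(s)+O(\epsilon)\lesssim s^\delta+O(\epsilon).
\end{equation*}
Thus \eqref{convexity/2} gives
\begin{equation*}
\int_Q\Big|\tilde\rho(s')^{\frac{1+k}2}-\sigma_s^{\frac{1+k}2}\Big|^2\lesssim s^\delta+O(\epsilon).
\end{equation*}
This also holds with $s$ in place of $s'$. The triangle inequality therefore lets us replace $\sigma_s$ by $\tilde\rho(s)$. Letting $\epsilon\to0$ proves \eqref{key/Cauchy}.
\end{proof}

For $\xi_1,\xi_2\geq0$, we have $|\xi_1-\xi_2|^{p+2}\leq|\xi_1^{1+k}-\xi_2^{1+k}|^2$. So \eqref{key/Cauchy} implies
\begin{equation}\label{key/Cauchy 2}
\big\||v(s)|-|v(s')|\big\|_{L^{p+2}}\lesssim s^{\frac\delta{p+2}}\qtq{for}0<s'\leq s\leq1.
\end{equation}
Hence $|v(s)|$ converges in $L^{p+2}$ as $s\to0$. We denote the limit by $a$. By \eqref{key/Cauchy}, \eqref{key/bounded}, and Fatou's lemma,
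\begin{equation}\label{key/a}
\big\||v(s)|^{1+k}-a^{1+k}\big\|_{L^2}\lesssim s^{\delta/2}\qtq{and}\|a\|_{L^{p+2}}+\|xa\|_{L^2}\lesssim1.
\end{equation}

\begin{proof}[Proof of Theorem \ref{key theorem}]
By \eqref{key/dictionary}, the estimate \eqref{intro/key} is \eqref{key/K}. The function $t^{d/2}|u(t,tx)|=|v(1/t,x)|$ converges to $a$ in $L^{p+2}$. By the weighted bound in \eqref{key/bounded}, it also converges in $L^2$. In particular, $\|a\|_{L^2}=\|u_0\|_{L^2}$.

Now suppose that $p\leq\frac1d$ and $u_0\neq0$. Then $\alpha>1$ and $\mu=2(\alpha-1)$. The function $P(a^2)$ is integrable and nonzero, so it is not constant. We may therefore choose a vector field $\chi\in C_c^\infty$ with $\int P(a^2)\dv\chi=1$. As $K(s)=o(s^{-\alpha})$, the momentum equation gives
\begin{equation*}
\frac{d}{ds}\int m\cdot\chi=\int\big(S:D\chi-\rho\,\Delta\dv\chi\big)+s^{-\alpha}\int P(\rho)\dv\chi=s^{-\alpha}(1+o(1))
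\end{equation*}
as $s\to0$. Thus $s^{\alpha-1}|\int m\cdot\chi|\to(\alpha-1)^{-1}$. Since $|\int m\cdot\chi|\leq\|\chi\|_{L^\infty}\|u_0\|_{L^2}\sqrt K$, we conclude that $\liminf_{s\to0}s^\mu K(s)>0$.
\end{proof}

\section{Proofs of Theorems \ref{decay theorem} and \ref{scattering theorem}}\label{decay}

By time reversal, we need only consider $t>0$. Every exponent $q$ in these two theorems satisfies $H^1\hookrightarrow L^q$. For $0<t\leq1$, \eqref{intro/decay} therefore follows from the conservation of mass and energy. For $t\geq1$, \eqref{key/dictionary} shows that \eqref{intro/decay} is equivalent to
\begin{equation}\label{decay/goal}
\sup_{0<s\leq1}\|v(s)\|_{L^q}\lesssim1.
\end{equation}

\begin{proof}[Proof of Theorem \ref{decay theorem}]
By \eqref{key/bounded}, we may assume that $p+2<q<q_*$. Define $\vartheta$ by
\begin{equation*}
\tfrac1q=\tfrac{1-\vartheta}{p+2}+\vartheta\big(\tfrac12-\tfrac1d\big).
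\end{equation*}
By \eqref{intro/qstar}, our range of $q$ corresponds to $0<\vartheta<\frac{\kappa}{p+2+\kappa}$. As $\kappa=2\delta/\mu$, this means that
\begin{equation*}
c_0=\tfrac{(1-\vartheta)\delta}{p+2}-\tfrac{\vartheta\mu}{2}>0.
\end{equation*}

Fix $s\in(0,1]$. For $j\geq0$, let $s_j=\max(2^{-j},s)$ and $h_j=|v(s_{j+1})|-|v(s_j)|$. Then $h_j=0$ once $2^{-j}\leq s$, and $|v(s)|=|v(1)|+\sum_jh_j$. By \eqref{key/Cauchy 2} and \eqref{key/K},
\begin{equation*}
\|h_j\|_{L^{p+2}}\lesssim2^{-\frac{j\delta}{p+2}}\qtq{and}\|\nabla h_j\|_{L^2}\lesssim2^{\frac{j\mu}2}.
\end{equation*}
The Gagliardo--Nirenberg inequality gives
\begin{equation*}
\|h_j\|_{L^q}\lesssim\|h_j\|_{L^{p+2}}^{1-\vartheta}\|\nabla h_j\|_{L^2}^{\vartheta}\lesssim2^{-c_0j}.
\end{equation*}
Summing over $j$ proves \eqref{decay/goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{scattering theorem}]
We have $p>\frac2d$, so $q_*=\frac{2d(p+3)}{3d-2}$. The hypothesis $p>p_*(d)$ is then equivalent to $q_*>\frac{dp}{dp-2}$. Fix $q$ with $\max\big(p+2,\frac{dp}{dp-2}\big)<q<q_*$, and define
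\begin{equation*}
\tfrac1r=\tfrac12-\tfrac{p}{2q},\qquad\tfrac2\gamma=\tfrac{dp}{2q},\qquad\tfrac1n=1-\tfrac{dp}{2q}.
\end{equation*}
The pair $(\gamma,r)$ is admissible. By Theorem \ref{decay theorem}, $\|u(t)\|_{L^q}^p\lesssim t^{-\frac{dp}2+\frac{dp}q}$. This power of $t$ lies in $L^n([1,\infty))$ precisely because $q>\frac{dp}{d p-2}$.

Let $Z\in\{1,\nabla,J\}$. Each of these commutes with $i\partial_t+\Delta$. Each also satisfies $|Z(|u|^pu)|\lesssim|u|^p|Zu|$; for $J$, this follows from $J=2it\,e^{i|x|^2/4t}\,\nabla\,e^{-i|x|^2/4t}$. By H\"older's inequality, there is $c_1>0$ such that
\begin{equation}\label{decay/nonlinear}
\big\|Z(|u|^pu)\big\|_{L^{\gamma'}_tL^{r'}_x([t_0,t_1])}\lesssim t_0^{-c_1}\|Zu\|_{L^\gamma_tL^r_x([t_0,t_1])}
\end{equation}
for $1\leq t_0<t_1<\infty$. The right-hand side is finite by Theorem \ref{well-posedness}. Taking $t_0$ large depending on $\|u_0\|_\Sigma$, the Strichartz estimates yield
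\begin{equation*}
\|Zu\|_{L^\infty_tL^2_x\cap L^\gamma_tL^r_x([t_0,\infty))}\lesssim\|Zu(t_0)\|_{L^2}\lesssim1.
\end{equation*}

By \eqref{decay/nonlinear} and the Duhamel formula, $e^{-it\Delta}Zu(t)$ is then Cauchy in $L^2$ as $t\to\infty$. Since $e^{-it\Delta}Ju=xe^{-it\Delta}u$, this proves scattering in $\Sigma$. Moreover, $\|Ju(t)\|_{L^2}\lesssim1$ for all $t\geq1$, so $v$ is bounded in $H^1$. This gives \eqref{decay/goal} for every exponent allowed by Sobolev embedding.
\end{proof}

\section{Long-range case}\label{long-range}

It remains to prove Theorem \ref{modified theorem}. We average $v$ at the length scale $s^{\alpha/2}$, on which the dispersive and nonlinear terms of \eqref{key/equation} balance. The average solves an ordinary differential equation up to an error. At $p=\frac2d$, the classical bound \eqref{intro/classical} would only show that this error is $O(s^{-1})$. Proposition \ref{main estimate} makes it integrable.

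\begin{proof}[Proof of Theorem \ref{modified theorem}]
The hypothesis on $p$ says that $1\leq\alpha<\frac65$. In particular, $p\leq2$, $\delta=\frac\alpha3$, and $\mu=\frac{2\alpha}3$. So \eqref{key/K} and \eqref{key/a} read
\begin{equation}\label{lr/input}
\|\nabla v(s)\|_{L^2}\lesssim s^{-\frac\alpha3}\qtq{and}\big\||v(s)|^{1+k}-a^{1+k}\big\|_{L^2}\lesssim s^{\frac\alpha6}.
\end{equation}
We measure errors in the norm $\|h\|_*=\|(1+|x|)^{-d}h\|_{L^1}$. It satisfies $\|h\|_*\lesssim\|h\|_{L^r}$ for all $1\leq r\leq2$.

Fix a probability density $\phi\in C_c^\infty$. Let $\ell=s^{\alpha/2}$, $\phi_\ell=\ell^{-d}\phi(\cdot/\ell)$, and $w(s)=v(s)*\phi_\ell$. By \eqref{lr/input},
\begin{equation}\label{lr/v-w}
\|v-w\|_{L^2}\lesssim\ell\|\nabla v\|_{L^2}\lesssim s^{\frac\alpha6}.
\end{equation}
For each $x$, the function $w(s,x)$ is $C^1$ in $s$, and \eqref{key/equation} gives
\begin{equation}\label{lr/ODE}
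w_s+is^{-\alpha}a^pw=i\Delta w+v*\partial_s\phi_\ell-is^{-\alpha}(R_1+R_2+R_3),
\end{equation}
where
\begin{equation*}
R_1=(|v|^pv)*\phi_\ell-|v|^pv,\qquad R_2=(|v|^p-a^p)v,\qquad R_3=a^p(v-w).
\end{equation*}

We estimate the right-hand side of \eqref{lr/ODE}. Since $\partial_s\phi_\ell=-\frac{\alpha}{2s}\dv(x\phi_\ell)$ and $\alpha\geq1$, the linear terms satisfy
\begin{equation*}
\|\Delta w\|_{L^2}+\|v*\partial_s\phi_\ell\|_{L^2}\lesssim\big(\ell^{-1}+s^{-1}\ell\big)\|\nabla v\|_{L^2}\lesssim s^{-\frac{5\alpha}6}.
\end{equation*}
Let $\frac1r=\frac12+\frac p{p+2}$. Then $1\leq r<2$ because $p\leq2$. By \eqref{key/bounded}, \eqref{key/a}, and \eqref{lr/v-w},
\begin{equation*}
\|R_1\|_{L^r}+\|R_3\|_{L^r}\lesssim\ell\,\|v\|_{L^{p+2}}^p\|\nabla v\|_{L^2}+\|a\|_{L^{p+2}}^p\|v-w\|_{L^2}\lesssim s^{\frac\alpha6}.
\end{equation*}
For $R_2$, we use the pointwise bound
\begin{equation*}
|R_2|\lesssim(|v|+a)^p\big||v|-a\big|\lesssim(|v|+a)^k\big||v|^{1+k}-a^{1+k}\big|.
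\end{equation*}
Both steps follow by considering separately the case where $|v|$ and $a$ are within a factor of two and the case where they are not. H\"older's inequality and \eqref{lr/input} then give $\|R_2\|_{L^{(p+2)/(p+1)}}\lesssim s^{\alpha/6}$.

Let $\Gamma(s)=\Lambda(1/s)$, so that $\Gamma'(s)=-s^{-\alpha}$. Combining the preceding estimates with \eqref{lr/ODE},
\begin{equation*}
\big\|\partial_s\big(e^{-i\Gamma a^p}w\big)\big\|_*\lesssim s^{-\frac{5\alpha}6}.
\end{equation*}
This is integrable at $s=0$ because $\alpha<\frac65$. Hence $e^{-i\Gamma a^p}w$ converges in $\|\cdot\|_*$ to a limit, which we call $\overline\Phi$. Let $D(s)=e^{-i\Gamma(s)a^p}v(s)-\overline\Phi$. By \eqref{lr/v-w} and $\alpha\geq1$,
\begin{equation}\label{lr/weak}
\|D(s)\|_*\lesssim s^{1-\frac{5\alpha}6}.
\end{equation}
As $|v(s)|\to a$, it follows that $|\Phi|=a$.

To upgrade \eqref{lr/weak} to $L^2$, note that $\|D(s)\|_{L^{p+2}}+\|xD(s)\|_{L^2}\lesssim1$ by \eqref{key/bounded} and \eqref{key/a}. Given $M\geq1$, we interpolate between $L^1$ and $L^{p+2}$ on $\{|x|\leq M\}$ and use the weighted bound outside. This gives
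\begin{equation*}
\|D(s)\|_{L^2}\lesssim\big(M^ds^{1-\frac{5\alpha}6}\big)^{\frac{p}{2(p+1)}}+M^{-1}.
\end{equation*}
Taking $M$ to be a small negative power of $s$, we obtain $c=c(d,p)>0$ such that
\begin{equation*}
\big\|\overline v(s)-e^{-i\Lambda(1/s)|\Phi|^p}\Phi\big\|_{L^2}=\|D(s)\|_{L^2}\lesssim s^c.
\end{equation*}
By \eqref{key/transform}, this is the estimate in Theorem \ref{modified theorem}.

Finally, any $\Phi$ satisfying that estimate has $|\Phi|=\lim_{s\to0}|v(s)|=a$. It must therefore equal $\lim_{s\to0}e^{i\Gamma(s)a^p}\overline v(s)$, which proves uniqueness.
\end{proof}

\end{document}
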